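# The minimax rates of inference in sparse regression with unknown design covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Gaussian linear regression with $n$ samples, $p\ge n^{1+\epsilon}$ covariates, unknown design covariance and any sparsity $s\lesssim n/\log p$. We determine, up to logarithmic factors, the minimax rate for every linear functional, for the noise variance, and for a coefficient under double sparsity. For linear functionals the debiased Lasso is always optimal. For the other two problems the familiar rate $n^{-1/2}+s/n$ is not optimal in general, and the true rate has five phases. When $p\asymp n$, these two problems admit root-$n$ inference up to sparsity $n^{2/3}$ rather than $n^{1/2}$. No larger exponent works for all ratios $p/n$.

## 1. Introduction

We observe $n$ independent copies of $(x,y)$, where
$$y=x^\top\theta+w,\qquad x\sim N(0,\Sigma)\text{ in }\mathbb R^p,\qquad w\sim N(0,\sigma^2)\text{ independent of }x.$$
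We also write $y$ for the response vector and $X$ for the design matrix. Fix $\kappa>1$ and $\alpha\in(0,1/2)$. Constants $c,C$ depend only on $\kappa$ and $\alpha$. Let
$$\Theta(s)=\{(\theta,\Sigma,\sigma):\ \|\theta\|_0\le s,\ \kappa^{-1}I\preceq\Sigma\preceq\kappa I,\ 0<\sigma\le1\}.$$
The *doubly sparse* class $\Theta_2(s)\subset\Theta(s)$ also requires the first row of $\Sigma^{-1}$ to have at most $s$ nonzero entries. For a functional $\psi$, the half-length of the shortest honest fixed-length confidence interval is
$$R(\psi;\Theta)=\inf\Big\{r:\ \sup_\Theta\mathbb P(|\hat\psi-\psi|>r)\le\alpha\text{ for some estimator }\hat\psi\Big\}.$$

### Previous results

The debiased Lasso [1–3] and the testing framework of Javanmard and Lee [4] assume $s=o(\sqrt n/\log p)$. The basic question is what can be achieved beyond this sparsity.

**Linear functionals.** Cai and Guo [5] proved the rate $n^{-1/2}+s\log p/n$ for one coefficient. They also treated flat loadings with very small or very large support. Xie and Huang [6] gave an upper bound for arbitrary loadings and matched it, up to logarithms, for $s\lesssim\sqrt n/\log p$. For larger $s$ they matched it in general only by a low-degree computational bound, leaving the statistical rate open. Both papers assume $s\lesssim p^\gamma$ with $\gamma<1/2$.

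**Double sparsity and noise variance.** The rate $n^{-1/2}+s\log p/n$ is attainable [7–10]. It is known to be optimal when $s$ is polynomially smaller than $\sqrt p$, but the lower bounds stop growing at $\sqrt p/n$. For $\sigma^2$, the rate $\sqrt p/n$ is attainable if $\Sigma$ is known or can be estimated accurately in operator norm [10, 11].

**Dense models.** Verzelen and Gassiat [10] and Kong and Valiant [12] studied unknown $\Sigma$ without sparsity. For $p/n$ bounded and larger than one, Lu [13] found the exact dense rate for a linear functional. It is polynomially slower than $n^{-1/2}$.

Thus the range $\sqrt p\ll s\ll n$ was open even for a single coefficient. When $p\asymp n$, this is the whole range beyond $\sqrt n$.

### New results

Assume throughout that $n\ge C$, $p>n$ and $1\le s\le cn/\log p$. Let $\|\xi\|_{(m)}$ be the Euclidean norm of the $m$ entries of $\xi$ that are largest in absolute value. Put
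$$\mathsf L=(\log n)^{-C}\,n^{-C/\log(p/n)}.$$
If $p\ge n^{1+\epsilon}$, the second factor is at least the constant $e^{-C/\epsilon}$.

**Theorem 1 (all linear functionals).** For $\xi\ne0$, let
$$\Psi=\Big(\frac1{\sqrt n}+\frac sn\Big)\|\xi\|_{(s^2\wedge n)}.$$
Then $R(\xi^\top\theta;\Theta(s))\le C\Psi\log p$. If $p\ge Cn$, no test of $\xi^\top\theta=0$ against $|\xi^\top\theta|\ge2\mathsf L\Psi$ has both error probabilities at most $\alpha$ over $\Theta(s)$. In particular, $R(\xi^\top\theta;\Theta(s))\ge\mathsf L\Psi$.

**Theorem 2 (noise variance and double sparsity).** Let $R$ be either $R(\sigma^2;\Theta(s))$ or $R(\theta_1;\Theta_2(s))$. Then
$$R\le C\Big[\frac1{\sqrt n}+\min\Big\{\frac{s\log p}n,\ \frac{\sqrt p}n+\frac{s^{3/2}\sqrt p\,\log^{7/2}p}{n^2}\Big\}\Big].$$
If $p\ge Cn$, then
$$R\ge\mathsf L\Big[\frac1{\sqrt n}+\min\Big\{\frac sn,\ \frac{\sqrt p}n+\frac{s^{3/2}\sqrt p}{n^2}\Big\}\Big].$$

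The upper bound in Theorem 1 is known [6]. The new results are its lower bound and both bounds in Theorem 2. Ignoring logarithms, Theorem 2 gives the following rates for $n^{1+\epsilon}\le p\le n^{4/3}$.

| Range of $s$ | $[1,\sqrt n]$ | $[\sqrt n,\sqrt p]$ | $[\sqrt p,n^{2/3}]$ | $[n^{2/3},n^2/p]$ | $[n^2/p,n]$ |
|---|---|---|---|---|---|
| Rate | $n^{-1/2}$ | $s/n$ | $\sqrt p/n$ | $s^{3/2}\sqrt p/n^2$ | $s/n$ |

For $p\ge n^{4/3}$ the rate is $n^{-1/2}+s/n$ at every sparsity.

**Corollary.** Let $p=\lfloor\gamma n\rfloor$ and $s=\lfloor n^b\rfloor$, with $\gamma>1$ and $b\in(0,1)$ fixed.

1. For every $\gamma$ and every $b<2/3$, the rate $n^{-1/2}$ is attainable for $\sigma^2$ over $\Theta(s)$ and for $\theta_1$ over $\Theta_2(s)$.
2. If $\gamma\ge C$ and $b>2/3+C/\log\gamma$, it is attainable for neither.
3. If $\gamma\ge C$ and $b>1/2+C/\log\gamma$, it is not attainable for $\theta_1$ over $\Theta(s)$.

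**Scope.** The estimator in Theorem 2 searches over sparse supports, and I do not claim a polynomial-time version. The sharp logarithmic factors remain open. So does the adaptive problem of [6], in which the alternative is much sparser than the null. For bounded $p/n$, the upper bound of [13] shows that some polynomial factor in $\mathsf L$ is unavoidable in Theorem 1.

Below, $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ the Frobenius norm and $\|\cdot\|_*$ the nuclear norm.

## 2. Upper bounds

We use two standard facts [14]. With probability $1-o(1)$, the Lasso has $\ell_1$ error at most $Cs\sqrt{\log p/n}$. With the same probability, least squares over $s$-sparse vectors has squared $\ell_2$ error at most $Cs\log p/n$.

### 2.1 Linear functionals

Let $m=s^2\wedge n$, $\hat\Sigma=X^\top X/n$, and let $\xi'$ keep the $m$ largest entries of $\xi$. Let $g$ minimize $g^\top\hat\Sigma g$ subject to
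$$\|\hat\Sigma g-\xi\|_\infty\le C\|\xi'\|\big(\sqrt{\log p/n}+m^{-1/2}\big).$$
Since $\|\xi-\xi'\|_\infty\le\|\xi'\|/\sqrt m$, Bernstein's inequality shows that $\Sigma^{-1}\xi'$ is feasible with probability $1-o(1)$, with objective at most $C\|\xi'\|^2$. With $\hat\theta$ the Lasso, the estimator $\xi^\top\hat\theta+g^\top X^\top(y-X\hat\theta)/n$ has error
$$g^\top X^\top w/n+(\hat\Sigma g-\xi)^\top(\theta-\hat\theta)=O_P(\Psi\log p).$$

### 2.2 Learning a weak inverse of $\Sigma$

The matrix $\Sigma^{-1}$ cannot be estimated consistently. However, a second-order bias correction needs only a matrix $M$ for which $\Sigma M\Sigma$ and $\Sigma$ nearly agree on sparse vectors. Define
$$\|N\|_{\rm sp}=\sup\{|\delta^\top N\delta|:\ \|\delta\|=1,\ \|\delta\|_0\le2s\}.$$

**Proposition 3.** Let $s\le cn/\log^3p$. From $n$ samples of $N(0,\Sigma)$ one can construct a symmetric $M$ such that, with probability $1-o(1)$,
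$$\|M\|_F\le C\sqrt p,\qquad\|M\|\le C\sqrt{p/n}\,\log p,\qquad\|\Sigma M\Sigma-\Sigma\|_{\rm sp}\le C\frac{\sqrt{ps}}n\log^{5/2}p.$$

We solve $\Sigma M\Sigma=\Sigma$ by descent. After each step we replace the unknown residual by the smallest matrix that agrees with it on sparse vectors.

Let $J=\lceil C_0\log^2p\rceil$, and split the sample into $3J+1$ batches of size $m\asymp n/J$. Put $m_0=c_0m$ for a small constant $c_0$, and $h=2\lceil\log p\rceil$. With $\|\cdot\|_{S_h}$ the Schatten norm, define on symmetric matrices
$$\|N\|_\#^2=\|N\|_{S_h}^2+\|N\|_F^2/m_0.$$
Note that $\|N\|\le\|N\|_{S_h}\le\sqrt e\|N\|$. The gradient $W$ of $\|\cdot\|_\#$ at $N\ne0$ has dual norm one. The 2-uniform smoothness of Schatten norms [15] gives
$$\|N-H\|_\#^2\le\|N\|_\#^2-2\|N\|_\#\langle W,H\rangle+h\|H\|_\#^2.\tag{1}$$

**Lemma 4.** Given a symmetric $W$ of dual norm one, one batch suffices to construct a symmetric $M$ with $\langle W,\Sigma M\Sigma\rangle\ge c\|M\|_\#>0$, with probability at least $1-2e^{-cm}$.

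*Proof.* Let $\tau=1/m_0$. Let $V$ be the span of the eigenvectors of $W$ whose eigenvalues exceed $\tau$ in absolute value. Write $W=W_1+W_2$, with $W_1$ supported on $V$ and $\|W_2\|\le\tau$. Pairing $W$ with $\operatorname{sign}(W_1)$ gives $\tau\dim V\le(e+\tau\dim V)^{1/2}$, so $\dim V\le3m_0$.

Let $\Sigma_V$ and $S$ be the population and sample covariances compressed to $V$. For small $c_0$, the matrix $G=S^{-1/2}\Sigma_VS^{-1/2}$ satisfies $\|G-I\|\le1/5$ with the stated probability.

Clip the eigenvalues of $S^{1/2}W_1S^{1/2}$ to $[-C_1\tau,C_1\tau]$. Call the result $\tilde M$ and the remainder $\tilde E$, so that $\langle\tilde M,\tilde E\rangle=C_1\tau\|\tilde E\|_*$. Set
$$M=W_2+S^{-1/2}\tilde MS^{-1/2},\qquad E=S^{-1/2}\tilde ES^{-1/2}.$$
Then $W=M+E$ and $\|M\|\le C\tau$. Since $\|G\tilde MG-\tilde M\|\le C_1\tau/2$,
$$\langle E,\Sigma M\Sigma\rangle=\langle\tilde E,G\tilde MG\rangle+\langle E,\Sigma W_2\Sigma\rangle\ge\tfrac12C_1\tau\|\tilde E\|_*-\kappa^2\tau\|E\|_*\ge\tau\|E\|_*$$
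for large $C_1$. Also $\langle M,\Sigma M\Sigma\rangle\ge\kappa^{-2}\|M\|_F^2$.

Put $z=\sqrt{m_0}\|M\|_F$. Because $W$ has dual norm one, $1\le z+\|E\|_*$. Therefore
$$\langle W,\Sigma M\Sigma\rangle\ge c\tau\big(z^2+(1-z)_+\big)\ge c\tau(1+z)/3.$$
On the other hand, $\|M\|_\#\le C\tau(1+z)$. ∎

**Lemma 5.** Let $\hat\Sigma,\hat\Sigma'$ be the sample covariances of two batches, and let $\epsilon_m=C\sqrt{s\log p/m}$. For fixed symmetric $M$, with probability at least $1-C/p$,
$$\|\hat\Sigma-\Sigma\|_{\rm sp}\le\epsilon_m,\qquad\|\hat\Sigma M\hat\Sigma'-\Sigma M\Sigma\|_{\rm sp}\le\epsilon_m\|M\|_\#.$$

*Proof.* Fix a unit vector $\delta$ and let $z=Cs\log p\le m$. For a fixed vector $b$, Bernstein's inequality gives $|\delta^\top(\hat\Sigma-\Sigma)b|\le C\|b\|\sqrt{z/m}$ with probability at least $1-2e^{-z}$.

Let $X'$ be the second batch. Given $X'\delta$, with $\|X'\delta\|^2\le Cm$, the vector $\hat\Sigma'\delta$ is Gaussian with bounded mean and covariance at most $CI/m$. Hence, with probability at least $1-Ce^{-z}$,
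$$\|M\hat\Sigma'\delta\|\le C(\|M\|+\|M\|_F/\sqrt m)\le C\|M\|_\#.$$
Apply the Bernstein bound to each term of
$$\hat\Sigma M\hat\Sigma'-\Sigma M\Sigma=(\hat\Sigma-\Sigma)M\hat\Sigma'+\Sigma M(\hat\Sigma'-\Sigma).$$
Finish with a union bound over $1/4$-nets of the $2s$-dimensional coordinate spheres, which have at most $(9p)^{2s}$ points in total. ∎

*Proof of Proposition 3.* Let $N_0$ minimize $\|N\|_\#$ subject to $\|N-\hat\Sigma\|_{\rm sp}\le\epsilon_m$. Since $\Sigma$ is feasible, $\|N_0\|_\#\le C\sqrt{p/m}$.

Given $N_j$, use three fresh batches. Apply Lemma 4 to the gradient of the norm at $N_j$. Rescale the output to a matrix $M_j$ with $\|M_j\|_\#=(c_1/h)\|N_j\|_\#$, taking $M_j=0$ if $N_j=0$. For small $c_1$, (1) gives
$$\|N_j-\Sigma M_j\Sigma\|_\#\le(1-c/h)\|N_j\|_\#.$$
Using the other two batches, let $N_{j+1}$ minimize $\|N\|_\#$ subject to
$$\|N-(N_j-\hat\Sigma M_j\hat\Sigma')\|_{\rm sp}\le\epsilon_m\|M_j\|_\#.$$
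By Lemma 5, $N_j-\Sigma M_j\Sigma$ is feasible. Thus, with probability $1-o(1)$, for all $j<J$,
$$\|N_{j+1}\|_\#\le(1-c/h)\|N_j\|_\#,\qquad\|N_j-\Sigma M_j\Sigma-N_{j+1}\|_{\rm sp}\le2\epsilon_m\|M_j\|_\#.$$

Let $M=\sum_{j<J}M_j$. Summing the geometric series gives $\sum_j\|M_j\|_\#\le C\sqrt{p/m}$, which proves the first two bounds. For large $C_0$ we also have $\|N_J\|\le\|N_0\|_\#/p$. The identity
$$\Sigma-\Sigma M\Sigma=(\Sigma-N_0)+\sum_{j<J}(N_j-\Sigma M_j\Sigma-N_{j+1})+N_J$$
then gives $\|\Sigma-\Sigma M\Sigma\|_{\rm sp}\le C\epsilon_m\sqrt{p/m}$, which is the third bound. ∎

### 2.3 The upper bound in Theorem 2

Split the sample into four parts. On the first, compute the $s$-sparse least squares estimate $\hat\theta$. The error $\delta=\theta-\hat\theta$ is $2s$-sparse and satisfies $\|\delta\|^2\le Cs\log p/n\le1$. On the second, compute $M$. Condition on these two parts.

Let $r_i=y_i-x_i^\top\hat\theta$. Let $\hat b,\hat b'$ be the averages of $r_ix_i$ on the third and fourth parts, and let $\hat\sigma_0^2$ be the average of $r_i^2$ on the third. Then
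$$\hat\sigma_0^2=\sigma^2+\delta^\top\Sigma\delta+O_P(n^{-1/2}).$$
This gives the first term of the minimum. That term suffices when $s>cn/\log^3p$.

Otherwise use the corrected estimator
$$\hat\sigma^2=\hat\sigma_0^2-\hat b^\top M\hat b',$$
which is of the type used in [11] with $M=\Sigma^{-1}$. The vectors $\hat b,\hat b'$ are independent, with mean $\Sigma\delta$ and covariance at most $CI/n$. So the correction has mean $\delta^\top\Sigma M\Sigma\delta$ and variance at most
$$C\big(\|M\|_F^2/n^2+\|M\|^2\|\delta\|^2/n\big)\le Cp/n^2.$$
The bias is at most $\|\delta\|^2\|\Sigma M\Sigma-\Sigma\|_{\rm sp}\le Cs^{3/2}\sqrt p\log^{7/2}p/n^2$. This proves the bound for $\sigma^2$.

For $\theta_1$ over $\Theta_2(s)$, first subtract $\hat\theta_1x_1$ from $y$, using a separate part of the sample. We may then assume $|\theta_1|\le1$. The regressions of $x_1$ and of $y\pm x_1$ on $x_{-1}$ are $2s$-sparse. Their noise variances are $\sigma_1^2=1/(\Sigma^{-1})_{11}\in[\kappa^{-1},\kappa]$ and $\sigma_\pm^2=(\theta_1\pm1)^2\sigma_1^2+\sigma^2\le C$. Estimate all three and use $\theta_1=(\sigma_+^2-\sigma_-^2)/(4\sigma_1^2)$. ∎

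## 3. Tools for the lower bounds

We assume $p\ge Cn$ and argue along an arbitrary sequence with $n\to\infty$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. Distances between laws are in total variation unless stated otherwise.

It suffices to construct two priors that give mass $1-o(1)$ to separated subsets of the parameter class and induce close laws for the data. Covariates not mentioned in a construction are independent standard normals with zero coefficients.

Let $\varphi_K$ be the density of $N(0,K)$. For symmetric $\Delta,\Delta'$ of norm less than one,
$$\int\frac{\varphi_{I+\Delta}\,\varphi_{I+\Delta'}}{\varphi_I}=\det(I-\Delta\Delta')^{-1/2}.\tag{2}$$

### 3.1 The classical bound

**Lemma 6.** Let $x\sim N(0,I_m)$, $j\le\sqrt m\wedge n$, and $\|\delta\|_\infty\le\epsilon/\sqrt n$ with $\epsilon\le1/2$. Let $S$ be a uniform $j$-subset of $[m]$. The law of $n$ samples from $y=x^\top\delta_S+N(0,1-\|\delta_S\|^2)$, averaged over $S$, is within $C\epsilon$ of the law with $\delta=0$.

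*Proof.* By (2) and the comparison of the hypergeometric and binomial laws,
$$1+\chi^2=\mathbb E(1-\delta_S^\top\delta_{S'})^{-n}\le\mathbb Ee^{2\epsilon^2|S\cap S'|}\le\exp(e^{2\epsilon^2}-1).\qquad∎$$

Order the coordinates so that $|\xi_1|\ge|\xi_2|\ge\cdots$. Let $m_*$ maximize $m\xi_m^2$ over $m\le s^2\wedge n$. Then
$$m_*\xi_{m_*}^2\ge\|\xi\|_{(s^2\wedge n)}^2/(1+\log n).\tag{3}$$
Apply Lemma 6 with $m=m_*$, $j=\lfloor\sqrt{m_*}\rfloor$ and $\delta_i=\epsilon\operatorname{sign}(\xi_i)/\sqrt n$. This gives the testing lower bound $c\|\xi\|_{(s^2\wedge n)}/\sqrt{n\log n}$.

With $j=(s-1)\wedge\lfloor\sqrt{p-1}\rfloor$, the same lemma and the usual two-point bound give
$$R(\sigma^2;\Theta(s))\ge c\big(n^{-1/2}+(s\wedge\sqrt p)/n\big).\tag{4}$$
The two-point bound also gives $R(\theta_1;\Theta_2(s))\ge cn^{-1/2}$. So both theorems hold for $s\le\sqrt n$.

From now on $s>\sqrt n$. Set
$$D=\lceil\log^2n\rceil,\qquad q=\lfloor(p\wedge n^2)/4\rfloor,\qquad t=D^{-2}n^{-1/2},$$
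$$s_1=\frac s{8D},\qquad\pi=\frac{s_1}{2q},\qquad v=\pi t^2D^{-10},\qquad\varepsilon=t\sqrt{s_1}.$$
Note that $n\le q\le n^2$, $\varepsilon\le D^{-2}$, and $2^{-D}$ is negligible.

### 3.2 Sparse priors that imitate dense ones

The next two lemmas adapt moment matching from sequence models [16, 17].

**Lemma 7.** Let $d\in\{1,2\}$ and $\pi'\in[0,1]$. Let $\zeta\sim N(\mu,K)$ in $\mathbb R^d$, with $\|\mu\|/t+\|K\|/t^2\le\pi'D^{-9}$. Put $u=\zeta+\iota tg$, where $\iota\sim\mathrm{Bernoulli}(\pi')$, $g\sim N(0,I_d)$ and $\zeta$ are independent. There is a random vector $u^*$ with
$$\mathbb P(u^*\ne0)\le\pi',\qquad\|u^*\|\le Dt,$$
whose moments up to degree $D$ equal those of $\bar u=u\mathbf 1\{\|u\|\le Dt\}$.

We call $u$ the *dense version* and $u^*$ the *sparse version*. Truncation changes the law of $u$, and its first four moments, negligibly.

*Proof.* Rescale so that $t=1$. For polynomials $P$ of degree at most $D$, put $\mathcal A(P)=\mathbb EP(\bar\zeta)-P(0)$. Let $\|P\|_\infty$ be the supremum on $[-1,1]^d$. By Markov's inequality for polynomials, each partial derivative increases this norm by a factor at most $D^2$. Taylor expansion at zero gives
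$$|\mathcal A(P)|\le\|P\|_\infty\Big(D^2\|\mathbb E\bar\zeta\|_1+D^4\,\mathbb E\big[\|\zeta\|_1^2e^{D^2\|\zeta\|_1}\big]\Big)\le C\pi'D^{-5}\|P\|_\infty.$$

Let $\nu$ be the uniform law on the cube, and let $P_j$ be its orthonormal product Legendre polynomials of degree at most $D$. They satisfy $\sum_j\|P_j\|_\infty^2\le(D+1)^4$. Hence $h=\sum_j\mathcal A(P_j)P_j$ satisfies $|h|\le C\pi'/D$ on the cube, and $\int Ph\,d\nu=\mathcal A(P)$. Give $u^*$ the law
$$(1-\pi')(\delta_0+h\nu)+\pi'\,\mathrm{Law}(\overline{\zeta+g}).$$
This measure is nonnegative because its last term dominates $c\pi'\nu$. It has total mass one, the required moments, and mass at least $1-\pi'$ at zero. ∎

**Lemma 8.** Let $\mathbb P_u=N(m(u),K)\otimes N(0,K'(u))$, where $m$ and $K'$ are polynomial in $u$ and $K,K'(0)\succeq cI$. Either factor may be absent. Suppose that
$$\|m(u)-m(0)\|+\|K'(u)-K'(0)\|_F=o(1)$$
uniformly over complex $u$ with $\|u\|\le2Dt$. Then the mixtures of $\mathbb P_u$ over the dense and sparse versions are at negligible distance.

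*Proof.* Whiten both factors at $u=0$. A standard Gaussian density shifted by a complex vector $b$ has $L^1$ norm $e^{\|\operatorname{Im}b\|^2/2}$. Formula (2) extends analytically to small complex symmetric matrices. With $\Delta'=\bar\Delta$ and Cauchy–Schwarz, it gives $\|\varphi_{I+\Delta}\|_{L^1}\le e^{\|\Delta\|_F^2}$.

So, for any event $\mathcal E$, the function $u\mapsto\mathbb P_u(\mathcal E)$ extends holomorphically to the complex ball, with modulus at most 2. By Cauchy's estimate, it differs from its Taylor polynomial of degree $D$ by at most $2^{1-D}$ on $\|u\|\le Dt$. That polynomial has the same expectation under $\bar u$ and $u^*$. ∎

Because the error is negligible, we may use Lemma 8 to exchange polynomially many independent coordinates, one at a time.

### 3.3 A correlation that the data cannot see

Identify $\mathbb R^{2q}$ with $\mathbb C^q$, and let $U$ be a Haar unitary matrix. We use two facts.

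* If $f$ is a function of independent Haar unitaries of size $N$ and is $L$-Lipschitz in Frobenius norm, then $\mathbb Ee^f\le e^{\mathbb Ef+CL^2/N}$ and $\operatorname{Var}f\le CL^2/N$. This follows from the log-Sobolev inequality of [18].
* If $\Pi$ is a fixed projection of complex rank $n$, then $\|\Pi U\Pi\|^2\le C_2n/q$ with probability $1-o(1)$. This follows from concentration on the sphere and a net argument.

Put $\rho=(1-\kappa^{-1})/10$ and $k=1+\lceil\log n/\log(q/(C_2n))\rceil$. Then $k\le2+\log n$ and $\rho^k\ge cn^{-C/\log(p/n)}$. Define the real $2q\times2q$ matrices
$$\Gamma=I-\rho(U+U^{-1}),\qquad F=U^k\Gamma^{-1}.$$
We have $\mathbb E\operatorname{tr}U^j=0$ for $j\ne0$. Expanding $\Gamma^{-1}$ as a geometric series therefore gives $\mathbb E\operatorname{tr}F=2q\phi$ with $\rho^k\le\phi\le2$. Let
$$\beta=2q\phi vD^{-3}=\phi\,\varepsilon^2D^{-13}\ge c\rho^kD^{-18}s/n.\tag{5}$$

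For $i\le D$, choose numbers $\varrho_i$ with $|\varrho_i|\le D^{-3}$. Draw $a^i,\ell^i\in\mathbb R^{2q}$, independently of $U$, as follows. The pairs $(a^i_j,\ell^i_j)$ are independent and have the law of Lemma 7 with
$$\pi'=\pi,\qquad\mu=0,\qquad K=v\begin{pmatrix}1&\varrho_i\\\varrho_i&1\end{pmatrix}.$$

In the sparse version, each vector has at most $2s_1$ nonzero entries, except with negligible probability. Moreover,
$$(F\ell^i)^\top a^j=\mathbf 1_{i=j}\,\varrho_iD^3\beta+O(\varepsilon t),\qquad(a^i)^\top\Gamma a^j=\mathbf 1_{i=j}\,2q(\pi t^2+v)+O(\varepsilon t),\tag{6}$$
with errors measured in $L^2$. Indeed, the entries are centered, with second moments $O(\pi t^2)$ and fourth moments $O(\pi t^4)$. So each form has variance $O(q\pi t^4)=O(\varepsilon^2t^2)$ given $U$. The traces of $F$ and $\Gamma$ are $Ck\sqrt q$-Lipschitz in $U$, so they have variance $O(k^2)$ and contribute less.

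Thus $F\ell^i$ and $a^i$ are correlated. The next lemma shows that this correlation cannot be detected from $\Gamma a^i$, $F\ell^i$ and $n$ Gaussian samples. The idea of hiding a functional in high powers of the covariance comes from the dense problem [10, 12].

**Lemma 9.** Given $U$, let $Z^\circ$ have $n$ independent $N(0,\Gamma-I/4)$ rows. In the dense version, setting all $\varrho_i$ to zero changes the law of $\big(Z^\circ,(\Gamma a^i,F\ell^i)_{i\le D}\big)$ by $o(1)$.

*Proof.* Let $a_0^i,\ell_0^i$ be the contributions of the terms $\iota tg$. Since $F\Gamma=U^k$ and $FF^\top=\Gamma^{-2}$, we can represent $(\Gamma a^i,F\ell^i)$, given $U$, as
$$\Big(\Gamma a_0^i+\sqrt v\,(\Gamma^2-\tfrac14I)^{1/2}w^i,\ \ U^k\Gamma^{-1}\ell_0^i+\sqrt v\,(\Gamma^{-2}-\tfrac14I)^{1/2}\tilde w^i\Big)+\tfrac12\sqrt v\,G^i.$$
Here $w^i,\tilde w^i$ are standard Gaussian and, independently,
$$G^i\sim N\Big(0,\ I+4\varrho_i\begin{pmatrix}0&U^{-k}\\U^k&0\end{pmatrix}\Big).$$
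The functions of $\Gamma$ above are analytic on $|z-1|<1/2$, and $\|\Gamma-I\|\le1/5$. Replace them by their Taylor polynomials of degree $D$. Because of the added Gaussian $G^i$, this changes the law negligibly.

Represent the rows of $Z^\circ$ as $b_0z_j-b_1Uz_j$, where the $z_j$ are standard Gaussian, $b_0^2+b_1^2=3/4$ and $b_0b_1=\rho$. Let $\mathcal F$ be generated by all $z_j$ and $Uz_j$, and by all $U^lx$ with $|l|\le D+k$ and $x\in\{a_0^i,\ell_0^i,w^i,\tilde w^i:i\le D\}$. Everything except the $G^i$ is $\mathcal F$-measurable, with a law not depending on the $\varrho_i$. It suffices to show that, given $\mathcal F$, the vector $(G^i)_i$ is close to standard Gaussian.

Reveal the vectors in $\mathcal F$ one at a time. Each is independent of $U$ or is the image or preimage of a vector already known. By invariance of Haar measure, $U$ given $\mathcal F$ is therefore uniform among unitaries with a prescribed restriction to a complex subspace $V=V_1+V_2$. Here $V_1$ is the complex span of the $z_j$, which is independent of $U$, and $\dim V_2\le16D^2$.

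Put $B=U\Pi_V$, where $\Pi_V$ is the projection on $V$. In the rest of this proof, matrices are complex. Telescoping gives, with probability $1-o(1)$,
$$\|B^k\|_F\le\|(U\Pi_{V_1})^k\|_F+k\sqrt{\dim V_2}\le\sqrt n\,(C_2n/q)^{(k-1)/2}+4kD\le CD^{3/2}.\tag{7}$$

Let $U,U'$ be independent draws given $\mathcal F$. By (2), the conditional $\chi^2$ divergence from the standard Gaussian satisfies $1+\chi^2=\mathbb Ee^f$, where
$$f=-2\sum_i\log\big|\det(I-16\varrho_i^2U'^{*k}U^k)\big|=2\sum_i\sum_{l\ge1}\frac{(16\varrho_i^2)^l}l\operatorname{Re}\operatorname{tr}\big[(U'^{*k}U^k)^l\big].$$
The conditional law of $U$ is invariant under $U\mapsto B+z(U-B)$ for $|z|=1$, and likewise for $U'$ with a phase $z'$. Each trace is a polynomial in $z$ and $\bar z'$, so averaging over the phases keeps only its constant term. Hence
$$\mathbb E\operatorname{tr}\big[(U'^{*k}U^k)^l\big]=\operatorname{tr}\big[(B^{*k}B^k)^l\big]\le\|B^k\|_F^2.$$
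Since $\sum_i\varrho_i^2\le D^{-5}$, (7) gives $\mathbb Ef\le CD^{-2}$.

Finally, $f$ is a $Ck\sqrt qD^{-5}$-Lipschitz function of two Haar unitaries on $V^\perp$, which has dimension at least $q/2$. So $\mathbb Ee^f\le\exp(CD^{-2}+Ck^2D^{-10})\to1$. ∎

## 4. The lower bound in Theorem 1

Let $T=[n]$, $H=\|\xi_T\|=\|\xi\|_{(n)}$ and $e=\xi_T/H$. By (5) and Section 3.1, it suffices to prove a testing lower bound of order $\beta H$ when $\beta\ge n^{-1/2}$.

**Step 1: two priors.** Take one sparse pair $(a,\ell)$ with $\varrho=\pm D^{-3}$. Let $\mathcal B$ be a block of $2q$ coordinates outside $T$. Generate an observation from independent $y\sim N(0,1)$ and $x_T\sim N(0,I)$ by
$$x_{\mathcal B}=y\,\Gamma a+(e^\top x_T)F\ell+N(0,\Gamma).$$
Computing the conditional law of $y$ gives
$$\sigma^{-2}=1+a^\top\Gamma a,\qquad\theta_{\mathcal B}=\sigma^2a,\qquad\theta_T=\tau e,\qquad\tau=-\sigma^2(F\ell)^\top a.$$
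Also $\|\Sigma-I\|\le2\rho+o_P(1)$. By (6), $\tau=\mp\sigma_0^2\beta+O_P(\varepsilon t)$ for a deterministic $\sigma_0\to1$.

**Step 2: indistinguishability.** Given $y$, $X_T$ and $U$, a pair $(a_j,\ell_j)$ enters only through the mean of $X_{\mathcal B}$. A value of norm at most $2Dt$ shifts that mean by $O(\sqrt nDt)=o(1)$, outside a negligible event. Lemma 8 lets us pass to the dense version. Lemma 9 then lets us set $\varrho=0$, after which the two laws coincide. So the original laws are at distance $o(1)$.

**Step 3: making $\theta_T$ sparse.** Work on the event that $|\tau|\le2\beta$ and $\sigma^2\ge1/2$. Put $\pi_j=2\beta|e_j|D^9/t$ for $j\in T$. Then
$$\sum_{j\in T}\pi_j\le2\beta\sqrt nD^9/t=o(s).$$
For each $j$ with $\pi_j\le1$, independently replace $\theta_j$ by the sparse version in Lemma 7 with $\mu=\theta_j$, $K=0$ and $\pi'=\pi_j$. Keep $\Sigma$ and $\sigma$ unchanged. Now $\|\theta\|_0=o_P(s)$.

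Apply Lemma 8 to the law of $y$ given $X$. Up to negligible error, this replacement has the same effect as adding $\sum_j\iota_jtg_jX_j$ to $y$, where $X_j$ is the $j$th column. That is the same random transformation of the data under both priors, so their distance remains $o(1)$.

The replacement changes $\xi_T^\top\theta_T$ by $O_P(DtH)$. Since $\|\xi_{\mathcal B}\|_\infty\le H/\sqrt n$, we have $\xi_{\mathcal B}^\top\theta_{\mathcal B}=O_P(\varepsilon H/\sqrt n)$. Add the constant $\sigma_0^2\beta H/\xi_1$ to $\theta_1$ under both priors. Under the two signs we then have, respectively,
$$\xi^\top\theta=O_P\Big(\frac H{D\sqrt n}\Big)\qquad\text{and}\qquad\xi^\top\theta=(2+o_P(1))\beta H.$$

**Step 4: making the null exact.** Under the first prior, choose a uniform subset $S\subset[m_*]$ of size $j=\lfloor\sqrt{m_*}\rfloor$. Add $\delta_S$ to $\theta$, where $\delta_i=-\xi^\top\theta/(j\xi_i)$, and reduce $\sigma^2$ by $\|\delta_S\|^2$. Then $\xi^\top\theta=0$ exactly.

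By (3), $\|\delta\|_\infty=o_P(n^{-1/2})$. Lemma 6, applied to $x_T$ and the normalized residual $w/\sigma$, shows that the law of the data changes by $o(1)$. Sparsity is preserved because $\beta\ge n^{-1/2}$ implies $j\le\sqrt n=o(s)$. ∎

## 5. The lower bound in Theorem 2

We add a block of covariates that are noisy measurements of $D$ latent factors linked in a chain. The two hypotheses will have different noise variances. Their data will differ only through a sign at one end of the chain, which the next lemma shows to be undetectable.

### 5.1 A chain forgets its boundary

**Lemma 10.** Let $f_i\sim N(0,K_i)$, $1\le i\le D$, be independent vectors in $\mathbb R^n$, with $\operatorname{tr}K_i\le Cn$ and $\|K_i\|\le Cn/s_1$. Let $f_0$ be fixed with $\|f_0\|^2\le Cn$, and put $f_{D+1}=\pm f_0$. Given these vectors, let $Y_0,\dots,Y_D$ be independent $n\times q$ matrices, where $Y_i$ has independent columns with law
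$$N\Big(0,\ I+\frac\mu q(f_i-f_{i+1})(f_i-f_{i+1})^\top\Big).$$
If $\mu\le1$ and $\vartheta:=\mu n/\sqrt{qs_1}\le2D^{-2}$, the laws of $(Y_0,\dots,Y_D)$ under the two signs are at distance $o(1)$.

*Proof.* At negligible cost, condition each $f_i$ on $\|f_i\|^2\le C'n$. Write $f_i=B_ig_i$ with $B_i=K_i^{1/2}$. Then $g_i$ is a standard Gaussian vector restricted to a symmetric convex set. Also write $f_0=B_0g_0$, with $B_0=f_0/\sqrt{s_1}$ and $g_0=\sqrt{s_1}$, and give $g_0$ the domain $[-\sqrt{s_1},\sqrt{s_1}]$.

*The interactions are weak.* For $i<D$, put $u=f_i-f_{i+1}$, $z=\mu\|u\|^2/q$ and $E_i=Y_iY_i^\top/q-I$. Up to a constant, the log-likelihood of $Y_i$ is
$$\mathcal V_i=\frac\mu2\,\frac{u^\top E_iu}{1+z}+\frac q2\,\psi(z),\qquad\psi(z)=\frac z{1+z}-\log(1+z).$$
We have $|\psi'(z)|\le z$, $|\psi''|\le1$, $\|\nabla z\|^2=4\mu z/q$ and $\nabla^2z=2\mu I/q$. Differentiating twice gives
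$$\Big\|\nabla_u^2\mathcal V_i-\frac{\mu E_i}{1+z}\Big\|\le C\mu z(1+\|E_i\|).$$
Let $B=[B_i,-B_{i+1}]$, so that $\|B\|^2\le Cn/s_1$ and $\|B\|_F^2\le Cn$. On the domain, $z\le C\mu n/q$. Hence the Hessian of $\mathcal V_i$ in $(g_i,g_{i+1})$ has norm at most
$$\mu\|B^\top E_iB\|+C\vartheta^2(1+\|E_i\|).\tag{8}$$

The sample covariance $\hat S$ of $q$ draws from $N(0,S)$ satisfies [19]
$$\mathbb E\|\hat S-S\|\le C\big(\sqrt{\|S\|\operatorname{tr}S/q}+\operatorname{tr}S/q\big).$$
Applied given the true $f_i$, this yields $\mathbb E\|E_i\|\le C$ and $\mu\,\mathbb E\|B^\top E_iB\|\le C(\vartheta+\vartheta^2)$. The term $\vartheta^2$ accounts for the conditional mean of $E_i$. By Markov's inequality, (8) is at most $1/10$ for all $i<D$, with probability $1-O(D\vartheta)=1-o(1)$.

*The posterior contracts.* On this event, consider the posterior of $(g_1,\dots,g_D)$ given $Y_0,\dots,Y_{D-1}$. On a product of convex sets, its density is proportional to
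$$\exp\Big(-\tfrac12\sum_{i\ge1}\|g_i\|^2+\sum_{i<D}\mathcal V_i(g_i,g_{i+1})\Big).$$
It is a Markov chain started at $g_0$. Given $g_i$, the law of the later variables is $4/5$-strongly log-concave. By Prékopa's theorem, so is the law of $g_{i+1}$. Changing $g_i$ to $g_i'$ changes the log-density of $g_{i+1}$ by a function with Lipschitz constant at most $\|g_i-g_i'\|/10$.

An $L$-Lipschitz change in the log-density of an $m$-strongly log-concave law moves it by at most $L/m$ in the Wasserstein distance $W_2$. This follows from the log-Sobolev and Talagrand inequalities [20]. So each transition contracts $W_2$ by a factor $1/8$.

Each $\mathcal V_i$ is even, so the chain started at $-g_0$ has the law of the negated chain. The posterior laws of $f_D$ and $-f_D$ are therefore within
$$2\sqrt{s_1}\,\|B_D\|\,8^{-D}\le C\sqrt n\,8^{-D}$$
in $W_2$.

*The last link.* The law of $Y_0,\dots,Y_{D-1}$ does not depend on the sign. The last matrix can be generated as $Y_D=Z+\sqrt{\mu/q}\,(\pm f_D-f_0)h^\top$, with $Z$ and $h$ standard Gaussian. Under the coupling of $f_D$ and $-f_D$ above, the two Gaussian means differ negligibly in expectation. ∎

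### 5.2 The noise variance

**Step 1: two priors.** Put
$$\eta=D^{-3}\min\{1,\sqrt{qs_1}/n\},\qquad\lambda=\eta/\varepsilon^2.$$
Let $A$ be the $D\times D$ tridiagonal matrix with diagonal entries $2$ and adjacent entries $-1$. Define $b^\pm\in\mathbb R^D$ and $\omega_\pm$ by
$$b_i^+=\beta,\qquad b_i^-=\beta\Big(1-\frac{2i}{D+1}\Big),\qquad\omega_+=0,\qquad\omega_-=\frac{4\beta^2}{D+1}.$$
With $e_i$ the standard basis vectors, direct calculation gives
$$Ab^\pm=\beta(e_1\pm e_D),\qquad(b^\pm)^\top Ab^\pm+\omega_\pm=2\beta^2.\tag{9}$$

Under the sign $\pm$, draw the following independently of each other and of $U$:

* sparse pairs $(a^i,\ell^i)_{i\le D}$ with $\varrho_i=D^{-3}b_i^\pm/\beta$;
* a vector $a'\in\mathbb R^q$ with independent sparse entries from Lemma 7, where $\pi'=\pi$, $\mu=0$ and $K=\lambda\omega_\pm/q\le\pi t^2D^{-9}$;
* a $q\times D$ matrix $\Lambda$ with independent $N(0,\lambda A/q)$ rows.

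Put $a=\sum_ia^i$, $\bar a=(a,a')$ and $Q=[F\ell^1,\dots,F\ell^D]$. For independent $z^\circ\sim N(0,\Gamma-I/4)$, $z\sim N(0,I_{2q})$ and $z'\sim N(0,I_q)$, the vector $(z^\circ+z/2,\ z'+2\Lambda Q^\top z)$ has covariance
$$\bar\Gamma=\begin{pmatrix}\Gamma&Q\Lambda^\top\\\Lambda Q^\top&I+4\Lambda Q^\top Q\Lambda^\top\end{pmatrix}.$$
Generate $y\sim N(0,1)$ and $x=y\,\bar\Gamma\bar a+N(0,\bar\Gamma)$. Then
$$\theta=\sigma^2\bar a,\qquad\sigma^{-2}=1+\bar a^\top\bar\Gamma\bar a.$$
We have
$$\|\bar a\|+\|Q\|=O_P(\sqrt D\varepsilon),\qquad\|\Lambda\|=O_P(\sqrt\lambda),\qquad\|\Lambda^\top a'\|=O_P(\sqrt{D\eta/q})=o_P(n^{-1/2}).\tag{10}$$
In particular $\|\Lambda Q^\top\|=o_P(1)$, so $\|\Sigma-I\|\le2\rho+o_P(1)$. Also $\|\theta\|_0\le2(D+1)s_1\le s/2$ with probability $1-o(1)$. Both priors therefore concentrate on $\Theta(s)$.

**Step 2: separation.** As in (6), $\|a'\|^2=q\pi t^2+\lambda\omega_\pm+O_P(\varepsilon t)$. Together with (6) and (10), this gives
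$$\sigma^{-2}=1+c_n+\lambda\omega_\pm+o_P(n^{-1/2}),$$
where $c_n=o(1)$ is deterministic and the same for both signs. By (5),
$$\lambda\omega_-\ge c\rho^{2k}D^{-36}\,\frac sn\min\Big\{1,\frac{\sqrt{ps}}n\Big\}.\tag{11}$$
We show next that the two laws of the data are at distance $o(1)$. This gives $R(\sigma^2;\Theta(s))\ge c\lambda\omega_-$ whenever $\lambda\omega_-\ge n^{-1/2}$. With (4) and (11), it proves the lower bound for $\sigma^2$.

**Step 3: reduction to a chain.** By (6), $\|Q^\top a-b^\pm\|=O_P(D^{3/2}\varepsilon t)$. Using (10), we get, in Euclidean norm,
$$\bar\Gamma\bar a=(\Gamma a,\ \Lambda b^\pm+a')+o_P(n^{-1/2}).$$
Dropping the error term changes the law of the $n$ observations by $o(1)$. The two blocks of the design become
$$X^{(1)}=y(\Gamma a)^\top+Z^\circ+Z/2,\qquad X^{(2)}=ya'^\top+Z'+\big(2ZQ+y(b^\pm)^\top\big)\Lambda^\top,$$
where $Z^\circ,Z,Z'$ have independent rows distributed as $z^\circ,z,z'$.

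By Lemma 8, replace $a'$ by its dense version. Its part $\iota tg$ acts as the same random transformation of the data under both signs, so we may omit it. Integrate out its Gaussian part and $\Lambda$. By (9), given the remaining variables, $X^{(2)}$ has independent centered Gaussian columns with covariance
$$I+\frac\eta q\sum_{i=0}^D(f_i-f_{i+1})(f_i-f_{i+1})^\top,\tag{12}$$
where
$$f_i=2ZF\ell^i/\varepsilon\quad(1\le i\le D),\qquad f_0=-\beta y/\varepsilon,\qquad f_{D+1}=\pm f_0.$$

**Step 4: removing the correlations.** Replace the pairs $(a^i_j,\ell^i_j)$ by their dense versions, one at a time. At each replacement, condition on $y$, $Z$, $U$ and the other pairs. The two blocks are then independent Gaussians, as in Lemma 8.

Outside a negligible event, $\|y\|$ and $\|ZFe_j\|$ are at most $C\sqrt n$. On the same event, with the current pair set to zero, every $\|\ell^l\|\le CD\varepsilon$ and every $\|f_l\|\le CD\sqrt n$.

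A complex value of the pair of norm at most $2Dt$ changes the mean of $X^{(1)}$ by $O(1/D)$. It changes $f_i$ by at most $CD\sqrt{n/s_1}$. So it changes the covariance of all $q$ columns of $X^{(2)}$, in Frobenius norm, by at most
$$\sqrt q\cdot\frac\eta q\cdot\frac{CD^2n}{\sqrt{s_1}}\le\frac CD.$$
Lemma 8 therefore applies.

The data are now generated from $(Z^\circ,(\Gamma a^i,F\ell^i)_i)$ and independent randomness. By Lemma 9 we may set all $\varrho_i=0$. The two experiments then differ only in the sign of $f_{D+1}$ in (12).

**Step 5: the last sign.** Condition on $y,Z,Z^\circ,U$, all the $a^i$, and all the Bernoulli indicators. These variables have the same law under both signs, and they determine $X^{(1)}$. The $\ell^i$ are now independent centered Gaussian vectors with diagonal covariance entries $t^2\iota+v$.

Hence $f_i\sim N(0,ZS_iZ^\top)$ with $S_i=4F\operatorname{Cov}(\ell^i)F^\top/\varepsilon^2$. The matrix $S_i$ is independent of $Z$. Outside a negligible event, $\operatorname{tr}S_i\le C$ and $\|S_i\|\le C/s_1$. The standard Gaussian matrix bounds then give, outside a negligible event,
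$$\operatorname{tr}(ZS_iZ^\top)\le Cn,\qquad\|ZS_iZ^\top\|\le C(\operatorname{tr}S_i+n\|S_i\|)\le Cn/s_1.$$
Apply Lemma 10 with $\mu=(D+1)\eta$. The columns of $(D+1)^{-1/2}\sum_iY_i$ have covariance (12), so this matrix has the law of $X^{(2)}$. The two laws of the data are thus at distance $o(1)$. ∎

### 5.3 The doubly sparse coefficient

The instances from Lemma 6 used in (4), and those of Section 5.2, involve at most $p-1$ covariates. With probability $1-o(1)$ they satisfy
$$\|\theta\|_0\le s-1,\qquad\|\theta\|=o(1),\qquad\operatorname{Var}(y)=1,\qquad\|\Sigma-I\|\le2\rho+o(1).$$
Add a new first covariate $x_0=(y+g)/\sqrt2$, with $g$ an independent standard normal. This does not increase the distance between the laws of the data.

The enlarged covariance satisfies the eigenvalue bounds. The first row of its inverse is proportional to $(1,-\theta^\top/\sqrt2)$. In the regression of $y$ on $(x_0,x)$, the coefficient vector of $x$ is a multiple of $\theta$. So the enlarged model lies in $\Theta_2(s)$.

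The coefficient of $x_0$ is $\sqrt2\sigma^2/(1+\sigma^2)$. Its derivative in $\sigma^2$ is bounded below on $[0,1]$, so each separation in $\sigma^2$ gives a separation of the same order in this coefficient. Together with the parametric bound from Section 3.1, this completes the proof of Theorem 2. ∎
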